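\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\vi}{\textsf{(i)}\ }
\newcommand{\vii}{\textsf{(ii)}\ }
\newcommand{\viii}{\textsf{(iii)}\ }
\newcommand{\diag}{\operatorname{diag}}

\begin{document}
\setlength{\parindent}{6mm}
\setlength{\parskip}{3pt plus 5pt minus 0pt}

\centerline{\Large\textbf{On the size of a locus configuration}}
\vskip 4mm
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\footnotesize
The theory of quasiinvariants of a Coxeter group rests on the
Baker--Akhiezer function. Chalykh, Feigin and Veselov showed in \cite{CFV}
that a complex hyperplane arrangement with multiplicities has such a function
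exactly when it is a {\it locus configuration}, and raised the problem of
classifying these configurations. In the plane they can have any number of
lines and depend on any number of parameters. We prove that this never happens
in higher dimension: an irreducible locus configuration in $\C^r$, $r\ge3$,
has at most $Cr^4$ hyperplanes, where $C$ is an absolute constant. The theorem
covers affine configurations, and the generalised configurations of Berest and
Chalykh. Hence in each dimension $r\ge 3$ the corresponding integrable
Calogero--Moser operators form finitely many algebraic families.
\end{abstract}

\section{Definitions and main results}

Let $V$ be a complex vector space of dimension $r$ with a nondegenerate
symmetric bilinear form. A {\it configuration} is a finite set $\A\subset V$
of pairwise nonproportional nonisotropic vectors, called {\it roots}, together
with {\it couplings} $g_\alpha\in\C^*$. Only the lines $\C\alpha$ matter, and
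we rescale roots freely. A configuration defines the operator
$$
L=\Delta-\sum_{\alpha\in\A}\frac{g_\alpha(\alpha,\alpha)}{(\alpha,x)^2}.
$$
For $j\ge1$, the {\it $j$-th locus equation} at a root $\alpha$ is
\begin{equation}\label{locus}
\sum_{\beta\ne\alpha}
\frac{g_\beta(\beta,\beta)(\alpha,\beta)^{2j-1}}{(\beta,x)^{2j+1}}\equiv0
\qquad\text{on the hyperplane }(\alpha,x)=0 .
\end{equation}
We say that $\alpha$ has {\it multiplicity} $m$, a positive integer, if
$g_\alpha=m(m+1)$ and the first $m$ equations hold at $\alpha$. We call
$\alpha$ a {\it mirror} if the reflection $s_\alpha$ permutes the lines
$\C\beta$ and preserves the couplings. At a mirror all the equations hold.

A {\it locus configuration} \cite{CFV} is one in which every root has a
multiplicity. A {\it generalised locus configuration} is one in which every
root has a multiplicity or is a mirror. This includes the configurations of
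\cite{BC}, for which $L$ is proved there to be completely integrable.
A set of roots is {\it connected} if it is not a union of two nonempty mutually
orthogonal subsets. A configuration is {\it irreducible of rank $r$} if it is
connected and spans $V$.

Etingof and Ginzburg \cite{EG} used the Baker--Akhiezer function to prove that
the quasiinvariants of a Coxeter group form a Gorenstein algebra, and asked
what happens for other arrangements. The arrangements which have this function
are the locus configurations \cite{CFV}. In rank two they are all given by the
Wronskian construction of Berest and Lutsenko \cite{BL}; see also
\cite{Mu,FJ}. In higher rank the known irreducible examples are the Coxeter
configurations and three series of deformed root systems \cite{CFV,CV}, and
further generalised examples are collected in \cite{BC}. There are
classification theorems for configurations of type $A$ \cite{CV} and for real
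configurations with equal multiplicities \cite{CFV}. The general problem is
stated as open in \cite{CFV} and \cite{BC}. To our knowledge, the literature
contains no bound on the number of roots in any rank $r\ge3$.

Our main result is such a bound.

\begin{theorem}\label{main}
There is an absolute constant $C$ with the following property. If $\A$ is an
irreducible generalised locus configuration of rank $r\ge3$, then every
subspace of $V$ of dimension $k$ contains at most $Ck^4$ roots. In particular,
$|\A|\le Cr^4$.
\end{theorem}

\begin{theorem}\label{families}
\vi There is an absolute constant $m_0$ such that, in an irreducible
generalised locus configuration of rank $r\ge3$, every root of multiplicity at
least $m_0$ is a mirror. An irreducible locus configuration of rank $r\geq 3$
with all multiplicities at least $m_0$ is a Coxeter configuration.

\vii For each $r\ge3$, the irreducible generalised locus configurations of
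rank $r$ form finitely many algebraic families, and have finitely many
intersection lattices.
\end{theorem}

An {\it affine} locus configuration \cite{CFV} is a finite set of hyperplanes
$(\alpha,x)+y=0$ with multiplicities, subject to (\ref{locus}) with
$(\alpha,x)+y$ in place of $(\alpha,x)$, and likewise for $\beta$. We call it
irreducible if its normals form a connected set spanning $V$.

\begin{theorem}\label{affine}
There is an absolute constant $C'$ such that an irreducible affine locus
configuration in $\C^r$, $r\ge3$, has at most $C'r^4$ hyperplanes.
\end{theorem}

{\bf Remarks.} \vi Theorems \ref{main} and \ref{affine} fail for $r=2$, as the
dihedral arrangements show. Theorem \ref{main} with $k=2$ says that a planar
configuration with too many lines is not part of any irreducible configuration
of higher rank.

\vii By \cite[Section 6]{CFV}, if $\Box+u(x)$ satisfies Huygens' principle and
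has rational Hadamard coefficients, then $u$ is the potential of an affine
locus configuration. So Theorem \ref{affine} is also a finiteness theorem for
Hadamard's problem in this class.

\viii We do not obtain the full list of configurations, and we do not compute
$C$. The exponent $4$ may not be optimal; the system $B_r$ shows that it cannot
be less than $2$.

\medskip

The heart of the proof is rank three, which occupies Sections 4--7. An
inequality of Hirzebruch type shows that a large configuration has
quadratically many planes with at most four roots. In nearly all of them, the
locus equations let two roots determine the others up to finitely many choices.
We then show that a relation of this kind cannot hold quadratically often. The
counting follows the scheme of Elekes and Szab\'o \cite{ES}, with a Jacobian
test for degeneracy as in \cite{RSZ}. We have no general position hypothesis,
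and use semialgebraic regularity instead. The test is settled by the
representation theory of $\mathfrak{so}_3$. An analogous bound for
crystallographic arrangements was proved, by different means, by Cuntz
\cite{Cu}.

\section{The locus equations in a plane}

A {\it flat} is the set of roots in a subspace of $V$, and its {\it rank} is
the dimension of its span. A {\it pencil} is a flat of rank two. A flat is
{\it nondegenerate} if the form is nondegenerate on its span. Since roots are
nonisotropic, a flat spanned by a connected subset is connected.

Let $\Pi$ be a plane containing a root $\alpha$. Choose
$v\in\Pi\setminus\C\alpha$, and rescale the other roots of $\Pi$ so that they
lie in $v+\C\alpha$. On $\alpha^\perp$ we have $(\beta,x)=(v,x)$, and
different planes give nonproportional linear forms. So, as observed in
\cite{CFV}, equation (\ref{locus}) is equivalent to
\begin{equation}\label{plane}
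\sum_{\beta\in\A\cap\Pi,\ \beta\ne\alpha}
g_\beta(\beta,\beta)(\alpha,\beta)^{2j-1}=0
\qquad\text{for every plane }\Pi\ni\alpha .
\end{equation}
In particular, the equations pass to flats. If $(\alpha,\alpha)=1$ and
$v\perp\alpha$, write $\beta=v+c_\beta\alpha$. Then $(\alpha,\beta)=c_\beta$
and $(\beta,\beta)=(v,v)+c_\beta^2$. If $\Pi$ is nondegenerate and $(v,v)=1$,
then $c_\beta$ is the cotangent of the angle from $\alpha$ to $\beta$.

Put $\Gamma=\{2,4,\dots,24\}$. Call a configuration {\it admissible} if the
first equation holds at every root, and the first three hold at every root
whose coupling is not in $\Gamma$. Generalised locus configurations are
admissible. We shall prove Theorem \ref{main} for all irreducible admissible
configurations of rank $r\ge 3$; the extra generality is used in Section 9.
From now on $\A$ is admissible.

\begin{lemma}\label{basic}
\vi A pencil with exactly two roots consists of orthogonal roots.

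\vii If a pencil has $p$ roots and the first $p-1$ equations hold at its root
$\alpha$, then $s_\alpha$ preserves the pencil and its couplings.

\viii Let $U$ be a subspace and $\beta\notin U$ a root. If $t$ roots of $U$
are not orthogonal to $\beta$, then $U+\C\beta$ contains at least $t$ roots
outside $U$.
\end{lemma}

\begin{proof}
(i) is (\ref{plane}) with a single term.

(ii), which is in \cite{CFV}, follows from Vandermonde's determinant. For each
$c\ne0$, the sum of $g_\beta(\beta,\beta)c_\beta$ over the roots with
$c_\beta=\pm c$ vanishes. So both signs occur or neither does, and the two
couplings agree.

(iii) Each of the $t$ roots spans with $\beta$ a plane which contains a third
root, by (i). These third roots are distinct and lie outside $U$.
\end{proof}

A flat of rank $k$ with $n$ roots is called {\it stable} if every subspace $U$
with $0<\dim U<k$ contains fewer than $n\dim U/k$ of its roots.

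\begin{lemma}\label{stable}
Let $F$ be a connected flat of rank $k\ge3$ with $n$ roots. Suppose that its
flats of rank at most $k-2$ have at most $M$ roots. If $n>kM$, then $F$ is
stable.
\end{lemma}

\begin{proof}
Only a subspace $U$ of dimension $k-1$ spanned by roots of $F$ needs to be
considered. By connectedness, some $\beta\in F\setminus U$ is not orthogonal to
$U$. It is orthogonal to at most $M$ roots of $U$. By Lemma \ref{basic}(iii),
$|F\cap U|\le(n+M)/2$, which is less than $(k-1)n/k$.
\end{proof}

\section{A Hermitian inequality}

This section does not use the locus equations, and its results are essentially
known. Part (i) below follows from Langer's inequality \cite{La}. Quadratic
bounds such as (ii) and (iii) are in \cite{KL} and \cite{BDSW}. We give a short
proof by means of a balanced Hermitian metric, as in \cite{BP}.

\begin{proposition}\label{welch}
Let $F$ be a stable flat of rank $k$ with $n$ roots. Let $\omega$ be the number
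of ordered pairs of distinct roots of $F$ whose pencil contains no other root.

\vi If $k=3$, then $F$ has at least $n^2/108$ pencils with at most four roots.

\vii If $k=4$, then $\omega\ge c_0n^2$ for an absolute constant $c_0>0$.

\viii If $k\ge5$, then $\omega\ge(1-4/k)n^2$.
\end{proposition}

\begin{proof}
Consider the function $\sum_{\alpha\in F}\log h(\alpha,\alpha)$ on positive
Hermitian forms $h$ of determinant one on the span of $F$. Let $H\ne0$ be a
traceless Hermitian matrix with eigenvalues $\lambda_1\ge\dots\ge\lambda_k$,
and let $U_j$ be the span of the last $k-j$ eigenvectors. On the ray $h=e^{tH}$
the function is convex, and its slope at infinity is
$$
n\lambda_k+\sum_{j<k}(\lambda_j-\lambda_{j+1})\,|F\setminus U_j|
\ >\ \frac nk\sum_j\lambda_j=0 .
$$
So the function has a minimum, which we denote by $\langle\,,\rangle$. There
the orthogonal projections onto the lines $\C\alpha$ add up to $n/k$ times the
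identity. Normalize $\langle\alpha,\alpha\rangle=1$ and take the trace of the
square. We get
\begin{equation}\label{total}
\sum_{\alpha\ne\beta}|\langle\alpha,\beta\rangle|^2=\frac{n^2}k-n .
\end{equation}
For a pencil with $p$ roots, the sum of the projections has trace $p$ and rank
two, so its square has trace at least $p^2/2$. Hence the mean of
$|\langle\alpha,\beta\rangle|^2$ over pairs of distinct roots of the pencil is
at least $(p-2)/(2p-2)$. This is $1/4$ for $p=3$, $1/3$ for $p=4$, and at least
$3/8$ for $p\ge5$.

For $k=3$, it follows that at most $\frac83(n^2/3-n)$ ordered pairs lie in
pencils with $p\ge5$. At least $n^2/9$ pairs remain, and (i) follows. In any
rank we have $\frac14(n^2-n-\omega)\le n^2/k-n$, which gives (iii).

For (ii), call two roots close if $|\langle\alpha,\beta\rangle|^2\ge7/8$. Cover
$\PP^3$ by $K$ sets of pairwise close points. There are then at least $n^2/K-n$
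ordered close pairs of distinct roots. In a pencil with $p\ge3$ which contains
a close pair, the mean is at least $7/24$. So (\ref{total}) gives
$$
\frac{n^2}4-n\ \ge\ \frac14(n^2-n-\omega)+\frac1{24}\Big(\frac{n^2}K-n-\omega\Big),
$$
whence $\omega\ge n^2/(7K)$.
\end{proof}

\section{Small pencils in rank three}

In this section and the next three we prove the following.

\begin{theorem}\label{three}
There is a constant $C_3$ such that every irreducible admissible configuration
of rank three has at most $C_3$ roots.
\end{theorem}

Suppose not, and take a sequence of such configurations with
$n=|\A|\to\infty$. The symbols $O$, $o$ and the word ``bounded'' refer to this
sequence. We use freely that degrees, numbers of components and numbers of
isolated points are bounded in an algebraic family. By Lemma \ref{stable} and
Proposition \ref{welch}(i), there are at least $n^2/108$ pencils with at most
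four roots.

Normalize the roots to lie on the complex sphere $S=\{x:(x,x)=1\}$. We also
regard them as points of $\PP(V)$.

\begin{lemma}\label{angle}
Let a set $\Lambda_\alpha\subset\C$ of bounded size be given for each root
$\alpha$. Then $O(n^{3/2})$ pencils contain two roots $\alpha,\beta$ with
$(\alpha,\beta)^2\in\Lambda_\alpha$.
\end{lemma}

\begin{proof}
If $(\alpha,\beta)^2=1$, the pencil is degenerate, and each root lies in at
most two degenerate planes. For $c\ne1$, the curve $(\alpha,x)^2=c\,(x,x)$ in
$\PP(V)$ is a line or a smooth conic, and it determines $\C\alpha$ and $c$. Two
such curves share at most four points. So by the K\H{o}v\'ari--S\'os--Tur\'an
theorem \cite{KST}, our $O(n)$ curves have $O(n^{3/2})$ incidences with the
roots.
\end{proof}

A nondegenerate plane meets $S$ in a great circle $e\cos\phi+f\sin\phi$, where
$e,f$ is an orthonormal basis of the plane. The {\it shape} of points
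$\alpha_1,\dots,\alpha_k$ on it, at angles $\phi_1,\dots,\phi_k$, is the point
of $(\C^*)^{k-1}$ with coordinates $e^{i(\phi_j-\phi_1)}$. An irreducible curve
$\Theta$ of shapes is called {\it moving} if no difference $\phi_j-\phi_l$,
$j\ne l$, is constant on it. A tuple has {\it type} $\Theta$ if its shape lies
on $\Theta$ for some choice of $e,f$.

\begin{lemma}\label{types}
There is a finite list of moving curves such that, with $O(n^{3/2})$
exceptions, every pencil with at most four roots has three or four roots, has
all its couplings in $\Gamma$, and has a type from the list.
\end{lemma}

\begin{proof}
Lemma \ref{angle} disposes of the degenerate pencils and of those containing an
orthogonal pair. Consider a remaining pencil; it has $k=3$ or $4$ roots.

Suppose that it has a root $\alpha$ with $g_\alpha\notin\Gamma$. By Lemma
\ref{basic}(ii), $s_\alpha$ permutes the other roots. It fixes none of them,
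since there is no orthogonal pair. So $k=3$, and $s_\alpha$ exchanges two roots
$\beta,\gamma$ with $g_\beta=g_\gamma$. If $g_\beta\notin\Gamma$, the same
argument gives $g_\gamma=g_\alpha$. Thus $g_\beta\in\Gamma\cup\{g_\alpha\}$.
Seen from $\beta$, the roots $\alpha,\gamma$ are at angles $\theta,2\theta$,
and the first equation at $\beta$ becomes
$$
8g_\alpha\cos^4\theta+g_\beta(2\cos^2\theta-1)=0 .
$$
This leaves a bounded set of values of $(\alpha,\beta)^2$, depending only on
$g_\alpha$. So Lemma \ref{angle} applies again.

Now fix $g_1,\dots,g_k\in\Gamma$. We claim that the shapes of pencils with
these couplings which satisfy the first equation at every root form a variety
of dimension at most one. Put $c_j=\cot(\phi_j-\phi_1)$. The equation at
$\alpha_1$ is $\sum_{j\ge2}g_j(c_j+c_j^3)=0$. This proves the claim for $k=3$.
For $k=4$ it defines an irreducible surface, since its leading form defines a
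smooth cubic curve. The $g_j$ are positive, so the surface has a point with
$c_2=c_3\ne c_4$ and all $c_j\ne\pm i$. Near this point exactly one term of the
equation at $\alpha_2$ is unbounded. So that equation does not hold identically
on the surface, and the claim follows.

On a component of this variety which is not a moving curve, some
$(\alpha_j,\alpha_l)^2$ with $j\neq l$ is constant. Such components are covered
by Lemma \ref{angle}.
\end{proof}

Passing to a subsequence, we obtain $k\in\{3,4\}$, couplings
$g_1,\dots,g_k\in\Gamma$, a moving curve $\Theta$, a number $\varepsilon>0$,
and a set $T$ of at least $\varepsilon n^2$ pencils
$(\alpha_1,\dots,\alpha_k)$ with these couplings and of type $\Theta$. Each
pencil is taken with one ordering, so any two entries determine the member of
$T$. Let $A_j$ be the set of $j$-th entries.

\begin{lemma}\label{dichotomy}
We can choose the subsequence, $\varepsilon$ and $T$ so that one of the
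following holds.

{\sf (a)} Each $A_j$ lies on an irreducible curve $X_j\subset\PP(V)$ of bounded
degree.

{\sf (b)} Every curve of bounded degree contains $o(n)$ points of each $A_j$.
\end{lemma}

\begin{proof}
Choose the subsequence, $\varepsilon$, $T$, and irreducible varieties
$X_j\subset\PP(V)$ of bounded degree containing $A_j$, so that
$\sum\dim X_j$ is minimal. As long as some root is the $j$-th entry of a
nonzero number of members of $T$ smaller than $\varepsilon n/8$, delete these
members. At least $\varepsilon n^2/2$ members survive. Now a proper subvariety
of $X_j$ of bounded degree contains $o(n)$ points of $A_j$. Otherwise, along a
subsequence, one of its components would carry a positive proportion of $T$,
contrary to minimality.

No $X_j$ is a point, since a root lies in fewer than $n$ pencils. It remains to
exclude the case where, say, $X_1=\PP(V)$ and $X_2$ is a curve. Fix $\alpha_3$.
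Since $\Theta$ is moving, $\alpha_2$ determines $\alpha_1$ up to a bounded
number of choices. As $\alpha_2$ runs over $X_2$, the point $\alpha_1$
therefore stays on a curve of bounded degree. So each $\alpha_3$ occurs $o(n)$
times, and $|T|=o(n^2)$, a contradiction.
\end{proof}

\section{Roots on curves}

We exclude case (a) with the help of the following theorem of Raz, Sharir and
de Zeeuw.

\begin{theorem}[{\cite[Section 6]{RSZ}}]\label{cubic}
Let $X_1,X_2,X_3$ be irreducible complex plane curves of degree at most $d$,
not necessarily distinct, and let $A_j\subset X_j$ have at most $n$ points.
Then $A_1\times A_2\times A_3$ contains $O_d(n^{11/6})$ collinear triples of
distinct points, unless $X_1\cup X_2\cup X_3$ is a line or a cubic. \qed
\end{theorem}

\begin{proposition}\label{nocurves}
Case {\sf (a)} does not occur.
\end{proposition}

\begin{proof}
Let $X=\bigcup X_j$. Discard the boundedly many members of $T$ whose line is a
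component of $X$. The remaining lines meet $X$ in at least $k$ points, so
$\deg X\ge k$. By Theorem \ref{cubic}, the union of any three of the $X_j$ has
degree at most three. If $k=4$ and some $X_j$ were not a line, this would force
$\deg X\le3$. So either the $X_j$ are $k$ distinct lines, or $k=3$ and $X$ is a
cubic with a component which is not a line.

Consider the second possibility. The line of a member of $T$ meets $X$
transversally, exactly at $\alpha_1,\alpha_2,\alpha_3$. So after renumbering,
$X_1=X_2$ is not a line. Fix $\alpha_1$, smooth on $X$ and not a flex; this
omits boundedly many roots. Then $\alpha_3$ is a rational function of
$\alpha_2\in X_1$. For a general $x\in\alpha_1^\perp$, the expression
$$
\sum_{j=2,3}\frac{g_j(\alpha_j,\alpha_j)(\alpha_1,\alpha_j)}{(\alpha_j,x)^3}
$$
is a rational function of $\alpha_2$ of bounded degree. It vanishes on the
members of $T$ with first entry $\alpha_1$. As $\alpha_2\to\alpha_1$, the first
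term has a pole. The second has none, because $\alpha_3$ tends to a point other
than $\alpha_1$. So the function has boundedly many zeros, and $|T|=O(n)$, a
contradiction.

Now let the $X_j$ be distinct lines, given by linear forms $\ell_j$. For
vectors $\alpha\in X_1$ and $v\in V$, the plane spanned by $\alpha,v$ meets
$X_j$ at $v-r_j\alpha$, where $r_j=\ell_j(v)/\ell_j(\alpha)$. Put
$a=(\alpha,\alpha)$, $b=(\alpha,v)$, $d=(v,v)$. The first equation
(\ref{plane}) at $\alpha$ is
\begin{equation}\label{lines}
\sum_{j\ge2}g_j\big(bd-r_j(2b^2+ad)+3r_j^2ab-r_j^3a^2\big)=0 .
\end{equation}
This is a condition of bounded degree on $(\alpha_1,\alpha_2)\in X_1\times X_2$.
It holds for more than $O(n)$ points of $A_1\times A_2$, so it holds
identically in $\alpha\in X_1$ and $v\in V$. The same is true with any other
line in the role of $X_1$.

Let $z$ represent $X_1\cap X_2$, let $x$ represent another point of $X_1$, and
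put $\alpha=z+sx$. Let $I$ be the set of $j\ge2$ with $z\in X_j$. For $j\in I$
normalize $\ell_j(x)=1$, so that $r_j=\ell_j(v)/s$. The other terms of
(\ref{lines}) are regular at $s=0$. There are three cases.

1. Let $(z,z)\ne0$. The coefficient of $s^{-3}$ gives
$\sum_Ig_j\ell_j^3=0$. Evaluating at $x$, we get $\sum_Ig_j=0$, which is false.

2. Let $(z,z)=(z,x)=0$, that is, $X_1=z^\perp$. The coefficient of $s^{-1}$
gives $(z,v)^2\sum_Ig_j\ell_j(v)\equiv0$. Again $\sum_Ig_j=0$, which is false.

3. Let $(z,z)=0$ and $(z,x)\neq0$. Scale $z$ so that $(z,x)=1$, and put
$\ell=(z,\cdot)$. The coefficient of $s^{-1}$ gives
$\sum_Ig_j\ell_j(\ell_j-\ell)(2\ell_j-\ell)=0$. The form $\ell_j-\ell$ vanishes
at $z$ and $x$, so $\ell_j=\ell+\tau_j\ell_1$, with distinct numbers $\tau_j$.
The forms $\ell,\ell_1$ are independent, and we obtain
$$
\sum_Ig_j\tau_j=\sum_Ig_j\tau_j^2=\sum_Ig_j\tau_j^3=0 .
$$
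Since $|I|\le3$, all the $\tau_j$ vanish. Thus $X_2=z^\perp$. Exchanging $X_1$
and $X_2$, we are in case 2.
\end{proof}

\section{A determinant}

In this section and the next, $\Theta$ is any moving curve of shapes of triples
$(\alpha,\beta,\gamma)$. Call one of the three positions {\it central} if twice
its angle is congruent modulo $\pi$ to the sum of the other two, identically on
$\Theta$. If two positions were central, three times the difference of their
angles would be constant. So we can, and do, order the triple so that neither
$\alpha$ nor $\gamma$ is central.

Place $\gamma$ at angle $0$, $\alpha$ at angle $\theta$, and $\beta$ at angle
$\psi$. Remove finitely many points from $\Theta$, so that it is smooth and
$\theta,\psi,\psi-\theta$ are local coordinates on it with nonzero sines. After
removing finitely many more, the set $R\subset S^3$ of triples of type $\Theta$
is a smooth irreducible variety of dimension four. It is invariant under
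$SO_3(\C)$, and its three projections to $S\times S$ are \'etale.

At a point of $R$, let $M:T_\gamma S\to T_\alpha S$ be the derivative of
$\alpha$ with respect to $\gamma$, with $\beta$ fixed. It is invertible. Use
frames tangent and normal to the great circle. Sliding $\gamma$ along the
circle, and then rotating the circle about $\beta$, we find
\begin{equation}\label{pq}
M=\diag(p,q),\qquad p=1-\frac{d\theta}{d\psi},\qquad
q=\frac{\sin(\psi-\theta)}{\sin\psi}.
\end{equation}

Let $W$ be the variety of tuples $w=(\alpha,\beta,\gamma,\beta',\gamma')$ with
$(\alpha,\beta,\gamma)\in R$ and $(\alpha,\beta',\gamma')\in R$. The fibres of
$R$ over $\alpha$ are irreducible, being swept out by $\Theta$ under the
connected group $SO_2(\C)$. So $W$ is irreducible. It is \'etale over
$(\alpha,\gamma,\gamma')\in S^3$. Its fibre $\Sigma(\gamma,\gamma')$ over
$(\gamma,\gamma')$ is therefore a smooth surface, with local coordinate
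$\alpha$. Put
$$
N(w)=M(\alpha,\beta',\gamma')^{-1}M(\alpha,\beta,\gamma):\
T_\gamma S\to T_{\gamma'}S .
$$
Call $w$ {\it exceptional} if $\det(N(w_1)-N(w))=0$ for all $w_1$ in the
component of $\Sigma(\gamma,\gamma')$ through $w$. This is the vanishing of all
Taylor coefficients in $\alpha$, so it is a Zariski closed condition on $w$.

\begin{proposition}\label{key}
The exceptional points form a proper subvariety of $W$.
\end{proposition}

\begin{proof}
Suppose that all points are exceptional. Near a point
$(\alpha_0,\beta_0,\gamma_0)$, the variety $R$ is a graph over
$(\alpha,\gamma)$. So we may write $M=M(\alpha,\gamma)$, with $\alpha$ and
$\gamma$ in small connected neighbourhoods of $\alpha_0$ and $\gamma_0$.

Fix $\gamma,\gamma'$ near $\gamma_0$. The matrices
$N(\alpha)=M(\alpha,\gamma')^{-1}M(\alpha,\gamma)$ have singular pairwise
differences. Since $\det$ is a quadratic form, it vanishes on the span of the
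matrices $N(\alpha)-N(\alpha_0)$. Hence these matrices have a common kernel
vector, or their transposes do. Let $\widetilde M=M$ in the first case and
$\widetilde M=(M^t)^{-1}$ in the second. Consider the two-dimensional space of
vector fields
$$
\V_\gamma=\{\alpha\mapsto\widetilde M(\alpha,\gamma)u:\ u\in T_\gamma S\}.
$$
In either case we have found that $\V_\gamma\cap\V_{\gamma'}\ne0$. Each of the
two conditions is analytic in $(\gamma,\gamma')$, so one of them holds for all
$\gamma,\gamma'$. Fix $\widetilde M$ accordingly.

Two-dimensional spaces which meet pairwise either contain a common line or lie
in a common three-dimensional space. So the intersection or the sum of the
$\V_\gamma$ is a nonzero space $\V$ of dimension at most three. The family
$\V_\gamma$ is equivariant, so $\V$ is a module over $\mathfrak{so}_3$.
Evaluation $\V\to T_{\alpha_0}S$ is nonzero, because $SO_3(\C)$ is transitive on
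$S$. It commutes with the rotations about $\alpha_0$, which act on
$T_{\alpha_0}S$ with weights $\pm1$. Hence $\V$ is isomorphic to the standard
module $V$. In particular, it is the sum of the $\V_\gamma$.

An equivariant map from $V$ to vector fields is determined by its value at
$\alpha_0$, and $\operatorname{Hom}_{\mathfrak{so}_2}(V,T_{\alpha_0}S)$ has
dimension two. So the isomorphism $V\to\V$ has the form
$$
y\mapsto(\lambda+\mu J)\big(y-(y,\alpha)\alpha\big),
$$
where $J$ is the rotation of a tangent plane by $\pi/2$. The map
$T_{\gamma_0}S\to\V_{\gamma_0}\subset\V\cong V$ commutes with the rotations
about $\gamma_0$, so it has the form $\lambda'+\mu'J$. Write $c=\cos\theta$ and
$s=\sin\theta$. In the frames of (\ref{pq}), the orthogonal projection
$T_{\gamma_0}S\to T_\alpha S$ is $\diag(c,1)$. Thus
$$
\diag(p,q)^{\pm1}=(\lambda+\mu J)\,\diag(c,1)\,(\lambda'+\mu'J).
$$
Up to sign, the off-diagonal entries on the right are
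$\lambda\mu'c+\mu\lambda'$ and $\mu\lambda'c+\lambda\mu'$. They vanish for
varying $c$, and the matrix is invertible. So $\mu=\mu'=0$ or
$\lambda=\lambda'=0$. Therefore, for a constant $\kappa\ne0$,
\begin{equation}\label{four}
(p,q)=(\kappa c,\kappa),\quad(\kappa/c,\kappa),\quad(\kappa,\kappa c)
\quad\text{or}\quad(\kappa,\kappa/c).
\end{equation}

On the other hand, (\ref{pq}) gives $\cot\psi=(c-q)/s$. Differentiating, with
$\dot q=dq/d\theta$, we get
$$
\frac{d\psi}{d\theta}=\frac{1-qc+\dot qs}{1-2qc+q^2},
\qquad\text{so that}\qquad
p\,(1-qc+\dot qs)=qc-q^2+\dot qs .
$$
In the first two cases of (\ref{four}), this identity reduces to $c^2\equiv1$,
which is false. In the third it reduces to $(2-\kappa)s^2=0$. Then $q=2c$ and
$\cot\psi=-\cot\theta$, so $\gamma$ is central. In the fourth it reduces to
$(2\kappa-1)s^2=0$. Then $q=1/(2c)$ and $\cot\psi=\cot2\theta$, so $\alpha$ is
central. Both conclusions contradict our ordering of the triple.
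\end{proof}

\section{Counting triples}

We shall use the regularity lemma for semialgebraic graphs, in the following
bipartite form.

\begin{theorem}[see {\cite[Theorem 1.3]{FPS}}]\label{regular}
Let $E\subset\mathbb R^a\times\mathbb R^b$ be semialgebraic, and let
$\delta>0$. There is $K$ with the following property. Any sets
$P\subset\mathbb R^a$, $Q\subset\mathbb R^b$ with at most $t$ points have
partitions into at most $K$ parts $P_i$, $Q_j$, such that the blocks
$P_i\times Q_j$ which are neither contained in $E$ nor disjoint from $E$ have
total size at most $\delta t^2$. \qed
\end{theorem}

\begin{proposition}\label{count}
Let $A_1,A_2,A_3\subset S$ be sets with at most $n$ points, $n\to\infty$.
Suppose that every curve of bounded degree contains $o(n)$ points of each of
them. Then $A_1\times A_2\times A_3$ contains $o(n^2)$ triples of type
$\Theta$.
\end{proposition}

\begin{proof}
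By induction on $l$, a proper subvariety of $S^l$ of bounded degree contains
$o(n^l)$ points of a product of $l$ of our sets. In particular, the points
removed from $\Theta$ account for $o(n^2)$ triples.

Suppose that $R$ contains $\varepsilon n^2$ of the triples, along a
subsequence. By the Cauchy--Schwarz inequality, $W$ has at least
$\varepsilon^2n^3$ points with $\alpha\in A_1$,
$(\beta,\beta')\in Q=A_2\times A_2$ and $(\gamma,\gamma')\in P=A_3\times A_3$.
By Proposition \ref{key}, the exceptional ones project into a fixed proper
subvariety of $S^3$, so there are $o(n^3)$ of them. Call the others
{\it edges}, and regard an edge as joining $(\gamma,\gamma')\in P$ to
$(\beta,\beta')\in Q$. For large $n$, their number $e$ satisfies
$\varepsilon^2n^3/2\le e=O(n^3)$.

A {\it path} is an ordered pair of edges $(w_1,w_2)$ lying on the same
component of one surface $\Sigma(\gamma,\gamma')$. Its {\it ends} are the two
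corresponding points of $Q$. Call a path {\it good} if
$\det(N(w_1)-N(w_2))\ne0$. Since $w_1$ is not exceptional, the edges $w_2$ which
form a bad path with it have their $\alpha$ on a curve of bounded degree. So
there are $o(n^4)$ bad paths.

The fibre of $W$ over $(\beta,\beta')$ is a surface, immersed in $S\times S$ by
$(\gamma,\gamma')$. Its tangent plane at $w$ is the graph of $N(w)$. So a good
path is a transversal, hence isolated, intersection of the two surfaces
attached to its ends. Thus there is a constant $D$ such that at most $D$ good
paths have given ends. We also take $D$ to bound the number of components of
every $\Sigma(\gamma,\gamma')$.

Let $E$ be the image of $W$ under
$w\mapsto((\gamma,\gamma'),(\beta,\beta'))$. It is constructible, hence
semialgebraic. On $E$, the points $\beta,\beta',\gamma$ determine $\gamma'$ up
to boundedly many choices, so $|E\cap(P\times Q)|=O(n^3)$. Fix $\delta>0$ and
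apply Theorem \ref{regular} with $t=n^2$. Let $P^j$ be the union of the parts
$P_i$ for which $P_i\times Q_j$ meets $E$. For large $n$,
$$
\sum_j|P^j|\,|Q_j|\le2\delta n^4 .
$$
Let $e_j$ be the number of edges ending in $Q_j$. They lie on at most $D|P^j|$
components of the surfaces $\Sigma(\gamma,\gamma')$. Counting the paths with
both ends in $Q_j$, we get
$$
e_j^2\le D|P^j|\,\big(D|Q_j|^2+o(n^4)\big),
\qquad\text{so}\qquad e_j\le D|Q_j|\,|P^j|^{1/2}+o(n^3).
$$
The number of parts is bounded for fixed $\delta$. Summing over $j$, we obtain
$$
e\le D\Big(\sum_j|Q_j|\Big)^{1/2}\Big(\sum_j|P^j|\,|Q_j|\Big)^{1/2}+o(n^3)
\le D\sqrt{2\delta}\,n^3+o(n^3).
$$
For small $\delta$ this contradicts $e\ge\varepsilon^2n^3/2$.
\end{proof}

\noindent
{\bf Proof of Theorem \ref{three}.}
Case (a) of Lemma \ref{dichotomy} is excluded by Proposition \ref{nocurves}. In
case (b), keep only the first three entries of each member of $T$. Their shapes
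lie on a moving curve, namely the closure of the projection of $\Theta$. By
Proposition \ref{count}, $|T|=o(n^2)$, a contradiction. \qed

\section{Proofs of Theorems \ref{main} and \ref{families}}

Let $\A$ be an irreducible admissible configuration of rank $r\ge3$. Theorem
\ref{three} bounds its connected nondegenerate flats of rank three. Some more
work is needed because a flat can be degenerate. In this section ``bounded''
means bounded by an absolute constant.

\begin{lemma}\label{pencils}
Every pencil has at most $C_3+2$ roots.
\end{lemma}

\begin{proof}
Let $\Pi$ be the plane of the pencil. We may assume that it has at least three
roots, so that the pencil is connected.

Suppose that $\Pi$ is degenerate. Its radical is a line, and some root $\beta$
is not orthogonal to it. The flat in $\Pi+\C\beta$ is connected and
nondegenerate, so $\Pi$ contains at most $C_3$ roots.

Now let $\Pi$ be nondegenerate. Write vectors as $\beta=\beta_1+\beta_2$, with
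$\beta_1\in\Pi$ and $\beta_2\in\Pi^\perp$. If some root has $\beta_1\ne0$ and
$(\beta_2,\beta_2)\ne0$, then Theorem \ref{three} applies to $\Pi+\C\beta$. So
assume that $\beta_2$ is isotropic for every root with $\beta_1\ne0$.

By irreducibility, there is a root $\beta$ with $\beta_1\ne0$ and
$\nu:=\beta_2\ne0$. There is also a root $\gamma$ with $(\gamma,\nu)\ne0$. We
may assume that $\gamma_1\ne0$: otherwise $(\beta,\gamma)\neq0$, and we replace
$\gamma$ by a third root in the plane of $\beta$ and $\gamma$. Put
$$
U=\Pi+\C\nu,\qquad\Pi'=\C\gamma_1+\C\nu,\qquad\Pi''=U\cap\gamma^\perp .
$$
Let $\eta\in U\setminus\Pi$ be a root with $(\eta,\gamma)\ne0$. A third root in
the plane of $\eta$ and $\gamma$ has a nonisotropic second component, so its
first component vanishes. Hence $\eta\in\Pi'$. Thus every root of
$U\setminus\Pi$ lies in $\Pi'$ or $\Pi''$. The plane $\Pi'$ is degenerate, so it
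contains at most $C_3$ roots.

If all roots of $U\setminus\Pi$ lie in $\Pi'$, then Lemma \ref{basic}(iii),
applied to $\Pi$ and $\beta$, shows that $\Pi$ has at most $C_3+1$ roots.
Otherwise take a root $\eta\in\Pi''\setminus\Pi$. All but at most two roots
$\alpha\in\Pi$ are neither orthogonal to $\eta$ nor contained in $\Pi''$. For
each of them, the plane of $\alpha$ and $\eta$ contains a third root, which
must lie in $\Pi'$. These third roots are distinct, so $\Pi$ has at most
$C_3+2$ roots.
\end{proof}

\begin{lemma}\label{rank4}
Flats of rank at most four have bounded size.
\end{lemma}

\begin{proof}
Put $M=C_3+2$. First let $F$ be a connected flat of rank four, with $n>4M$
roots, whose span has a radical of dimension at most one. By Lemma
\ref{stable}, Proposition \ref{welch}(ii) and Lemma \ref{basic}(i), $F$ has at
least $c_0n^2$ ordered orthogonal pairs. By Lemma \ref{pencils}, any $M+1$
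roots of $F$ span at least two dimensions modulo the radical. So the roots of
$F$ orthogonal to all of them lie in a plane, and there are at most $M$ of
those. By \cite{KST}, there are $O(n^{2-1/(M+1)})$ orthogonal pairs. Hence $n$
is bounded.

Next let $F$ have rank three. If it is disconnected, then $|F|\le3M$. If it is
connected and nondegenerate, then $|F|\le C_3$. If it is connected and
degenerate, take a root $\beta$ not orthogonal to its radical. The flat spanned
by $F$ and $\beta$ is connected and has rank four. Its radical is a proper
subspace of the radical of $F$, so it has dimension at most one, and the first
paragraph applies. Thus all flats of rank at most three have at most $M_3$
roots, for an absolute constant $M_3$.

Finally, let $F$ be any flat of rank four, with $n$ roots. If it is not stable,
then $n\le4M_3$. If it is stable, then $c_0n^2\le nM_3$, since each root is
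orthogonal to at most $M_3$ roots of $F$.
\end{proof}

\noindent
{\bf Proof of Theorem \ref{main}.}
Let $M_4$ be the bound of Lemma \ref{rank4}. We show by induction on $k\ge4$
that a flat $F$ of rank $k$ has $n\le M_4\binom k4$ roots. Let $k\ge5$. If $F$
is stable, then by Proposition \ref{welch}(iii) and Lemma \ref{basic}(i) some
root of $F$ is orthogonal to at least $(1-4/k)n$ roots of $F$. These form a
flat of smaller rank, so
$$
n\le\frac k{k-4}\,M_4\binom{k-1}4=M_4\binom k4 .
$$
If $F$ is not stable, some subspace of dimension $j$, $0<j<k$, contains at least
$jn/k$ of its roots. For $j\le3$ this gives $n\le kM_4$. For $j\ge4$ it gives
$n\le\frac kjM_4\binom j4$. Both bounds are at most $M_4\binom k4$. \qed

\medskip
\noindent
{\bf Proof of Theorem \ref{families}.}
(i) Take $m_0=C_3+1$. By Lemmas \ref{pencils} and \ref{basic}(ii), the
reflection in a root of multiplicity at least $m_0$ preserves every pencil
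through that root, with its couplings. So the root is a mirror. Suppose that all
roots are mirrors. Their reflections permute the finite spanning set of unit
roots and their negatives, so they generate a finite subgroup of $O(V)$. This
subgroup preserves a Euclidean real form of $V$, so it is a Coxeter group. Each
of its reflections is conjugate to one of the generators. Hence $\A$ is its
full configuration of mirrors, with invariant multiplicities.

(ii) For fixed $r$, there are finitely many choices of the number of roots, the
subset of mirrors, the signed permutations by which the mirrors act on the unit
roots, and, by (i), the multiplicities of the other roots. Once these are
fixed, the conditions on the roots and couplings are algebraic. The number of
intersection lattices is finite because the number of hyperplanes is bounded.
\qed

\section{Affine configurations}

Consider an irreducible affine locus configuration in $\C^r$, $r\ge3$. Let $\A$
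be the set of its normal directions. For $\alpha\in\A$, let $Y_\alpha$ be the
set of numbers $y$ such that $(\alpha,x)+y=0$ is one of the hyperplanes. Denote
its coupling by $g_{\alpha,y}$, and put
$g_\alpha=\sum_{y\in Y_\alpha}g_{\alpha,y}>0$.

Fix $\alpha\in\A$ with $(\alpha,\alpha)=1$, and a plane $\Pi\ni\alpha$. Write
the other directions in $\Pi$ as $\beta=v+c_\beta\alpha$ with $v\perp\alpha$,
rescaling $Y_\beta$ accordingly. Let $y_0\in Y_\alpha$. On the hyperplane
$(\alpha,x)+y_0=0$ we have $(\beta,x)+y=(v,x)+y-c_\beta y_0$. So the $j$-th
equation at this hyperplane implies that, for every $\sigma\in\C$,
\begin{equation}\label{aff}
\sum_{(\beta,y):\ y-c_\beta y_0=\sigma}
g_{\beta,y}(\beta,\beta)\,c_\beta^{2j-1}=0 .
\end{equation}

\begin{lemma}\label{moments}
For $0\le l<|Y_\alpha|$ we have
$\sum_{\beta\in\A\cap\Pi,\ \beta\ne\alpha}g_\beta(\beta,\beta)\,c_\beta^{l+1}=0$.
\end{lemma}

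\begin{proof}
Take $j=1$ in (\ref{aff}), multiply by $\sigma^l$, and sum over $\sigma$. We
find that the polynomial
$\sum_{\beta,y}g_{\beta,y}(\beta,\beta)c_\beta(y-c_\beta t)^l$ in $t$ vanishes
on $Y_\alpha$. Its degree is at most $l$, so it is zero. Now take the
coefficient of $t^l$.
\end{proof}

\noindent
{\bf Proof of Theorem \ref{affine}.}
Summing (\ref{aff}) over $\sigma$, we see that $\A$ satisfies the $j$-th
equation at $\alpha$ whenever some hyperplane with normal $\alpha$ has
multiplicity at least $j$. By Lemma \ref{moments}, it satisfies the first three
equations at $\alpha$ whenever $|Y_\alpha|\ge5$. So either the first three
equations hold at $\alpha$, or there are at most four hyperplanes with normal
$\alpha$, each with coupling $2$ or $6$. In the second case
$g_\alpha\in\Gamma$. Thus $\A$ is admissible, and $|\A|\le Cr^4$ by Section 8.

Now choose $\Pi$ to contain a direction not orthogonal to $\alpha$. By Lemma
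\ref{moments} and Vandermonde's determinant, more than $|Y_\alpha|$ of the
numbers $c_\beta$ are nonzero. So $|Y_\alpha|\le C_3$ by Lemma \ref{pencils},
and there are at most $C_3Cr^4$ hyperplanes. \qed

\end{document}
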